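\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,algorithm,algorithmic,hyperref}
\newtheorem{assumption}{Assumption}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\epsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\Nd}{N_{\mathrm{det}}}
\newcommand{\Nr}{N_{\mathrm{rand}}}
\DeclareMathOperator{\smax}{smax}

\title{Accelerated Gaussian Cutting Planes:\\ Optimal Gradient Complexity of Smooth Convex Optimization\\ in Finite Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how many gradient queries are needed to minimize a smooth convex function on $\R^d$. We give a method whose error after $k$ queries is $O(e^{-k/(4d)}/k^2)$, assuming only a Lipschitz gradient. This improves on the rate $O(\min\{1/k^2,\sqrt{d\log k}/k^{2.5}\})$ of Jiang and Mokhtari, on its successors, and on cutting-plane methods. The resulting query complexity is optimal up to an absolute constant for all dimensions and accuracies, even among randomized methods. If the Hessian is also Lipschitz, we show that for every fixed $\gamma>0$, $O(d)$ gradients suffice to reach error $d^{-7/2+\gamma}$, whereas error $d^{-7/2-\gamma}$ requires $\Omega(d\log d)$ queries. This determines the complexity outside a window around $d^{-7/2}$. At error $d^{-7/2}$ itself, deterministic methods need $\Omega(d\log\log d)$ queries, so the formula that holds on both sides of the window fails inside it.
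\end{abstract}

\section{Introduction}
This paper concerns the problem
\begin{equation}\label{eq:problem}
\min_{x\in\R^d} f(x),
\end{equation}
where $f$ is convex and is accessed through its gradient. Nesterov's accelerated gradient method (NAG) \cite{Nes83} has error $O(1/k^2)$ after $k$ queries, which is optimal while $k$ is at most a small multiple of $d$ \cite{NY83}. For larger $k$, Jiang and Mokhtari \cite{JM23} obtained the faster rate $O(\sqrt{d\log k}/k^{2.5})$ with their quasi-Newton method A-QNPE, assuming that the Hessian is Lipschitz. Mokhtari and Patitucci \cite{MP26} recently improved this to $O(d/k^3)$. Cutting-plane methods \cite{Lev65,NY83} converge as $e^{-\Omega(k/d)}$ and eventually overtake all of these, but they do not accelerate: after $O(d)$ queries they only guarantee constant error. This leads to the following question.
\begin{quote}
\emph{What is the best rate that gradient queries allow in dimension $d$, and how much does a Lipschitz Hessian improve it?}
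\end{quote}

\textbf{Contributions.} Let $L_1$ and $L_2$ be the Lipschitz constants of the gradient and the Hessian, let $R$ bound the initial distance to a minimizer, and let $\eps$ be the target error. Put $\kappa_1=L_1R^2/\eps$ and $\kappa_2=L_2R^3/\eps$.
\begin{itemize}
\item With no assumption on the Hessian, we obtain the rate $O(L_1R^2e^{-k/(4d)}/k^2)$ (Theorem~\ref{thm:L1}). The corresponding complexity is $\Theta(d\log(1+\sqrt{\kappa_1}/d))$, and the lower bound holds for randomized methods (Theorem~\ref{thm:lower}).
\item With a Lipschitz Hessian and any fixed $\gamma>0$, we obtain the rate $O(L_2R^3e^{-\Omega(k/d)}/k^{7/2-\gamma})$ once $k$ exceeds a constant multiple of $d$ (Theorem~\ref{thm:L2}). The exponent $7/2$ is that of optimal second-order methods \cite{ASS19,CHJJS22}, but we query only gradients.
\item Whenever $\kappa_2\notin(d^{7/2-\gamma},d^{7/2+\gamma})$, the complexity is, up to factors depending only on $\gamma$,
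\begin{equation}\label{eq:Q}
Q=\min\{\sqrt{\kappa_1},d\}+d\log_+\min\Bigl\{\frac{\kappa_1}{d^2},\frac{\kappa_2}{d^{7/2}}\Bigr\},\qquad \log_+=\max\{\log,0\}.
\end{equation}
It is natural to expect \eqref{eq:Q} to hold over the whole range. We disprove this for deterministic methods (Theorem~\ref{thm:window}). The exact order inside the window remains open.
\end{itemize}
These are bounds on the number of queries. Our methods know the problem constants and compute centroids of Gaussian measures restricted to polyhedra. We make no claim about arithmetic cost, where quasi-Newton methods are much cheaper.

\textbf{Related work.} Counting a Hessian as $d$ gradients, lazy-Hessian methods need $O((d+d^{13/21}\kappa_2^{2/7})\log d)$ queries \cite{CLLZ25}, recently improved to $\tilde O(d+d^{1/7}\kappa_2^{2/7})$ \cite{ZCLZ26}. As observed in \cite{MP26}, for dense Hessians these bounds and the quasi-Newton bounds beat the better of NAG and cutting planes by at most logarithmic factors. Our gain over that benchmark is polynomial in $d$ in terms of the error, and up to a factor $\log d$ in terms of queries. The lower bounds show that no larger gain is possible.

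Acceleration has been combined with localization sets by Bubeck and Lee \cite{BL16} and, on the $\ell_1$ ball, by Loginov et al.\ \cite{LGD26}, whose method also alternates between accepted steps and cuts. Our upper bounds use accuracy certificates \cite{NOR10}, the contraction of \cite{DN23}, and a volume estimate in the spirit of \cite{BP90}. Our lower bounds build on smoothed maxima \cite{GN15}, the product-kernel smoothing and random shifts of \cite{LGD26}, the multiscale instances of \cite{NY83,BGP17}, the Wishart argument of \cite{BHSW20}, and a variant of the wall function of \cite{BJLLS19}.

\section{Preliminaries}
Throughout, $f$ is convex and differentiable, and it has a minimizer $x^*$ with $\|x^*\|\le R$. We write $f^*=f(x^*)$ and use the following assumptions.
\begin{assumption}\label{as:1}
The gradient of $f$ is $L_1$-Lipschitz.
\end{assumption}
\begin{assumption}\label{as:2}
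The Hessian of $f$ exists and is $L_2$-Lipschitz in the operator norm, where $L_2>0$.
\end{assumption}
Setting $L_i=\infty$ means dropping the corresponding assumption. Let $\Nd$ be the least number of gradient queries with which a deterministic method finds $x$ with $f(x)-f^*\le\eps$ for every such $f$. Let $\Nr\le\Nd$ be the analogous number for randomized methods that also see function values and succeed with probability at least $2/3$. By rescaling, both depend only on $(d,\kappa_1,\kappa_2)$. The letters $c,C$ denote positive absolute constants that may change from line to line. We recall that NAG has error at most $2L_1R^2/k^2$ after $k$ queries \cite{Nes83,BT09}.

\textbf{Gaussian centroids.} Let $\mu$ be the standard Gaussian measure on $\R^d$. For a convex set $K$ with $\mu(K)>0$, let $\mu_K$ be $\mu$ conditioned on $K$, with mean $z_K$ and covariance $\Sigma_K$. We use four standard facts.
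\begin{itemize}
\item[(F1)] A halfspace whose boundary contains $z_K$ has $\mu_K$-measure between $1/e$ and $1-1/e$ \cite[Lemma 5.12]{LV07}.
\item[(F2)] For $q\ne0$ and $\xi\sim\mu_K$, the density of $\ip q\xi$ is at most $(q^\top\Sigma_Kq)^{-1/2}$ \cite[Lemma 5.5]{LV07}.
\item[(F3)] $\Sigma_K\preceq I$, and $\|z_{K'}-z_K\|^2\le2\log(\mu(K)/\mu(K'))$ for convex $K'\subseteq K$.
\item[(F4)] The $\mu$-measure of an intersection of origin-symmetric slabs is at least the product of their measures \cite{Sid67}.
\end{itemize}
For (F3), the Brascamp--Lieb inequality \cite{BL76} bounds by $I$ the covariance of every exponential tilt of $\mu_K$. Hence $\E_{\mu_K}e^{\ip u{\xi-z_K}}\le e^{\|u\|^2/2}$. Restricting the expectation to $K'$ and applying Jensen's inequality with $u=z_{K'}-z_K$ gives the second claim.

\section{Accelerated Gaussian Cutting Planes}
In this section we present two methods, one for each assumption. The proofs are in Appendices~\ref{app:L1} and~\ref{app:L2}.

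\subsection{Cuts with a Margin}
We rescale so that $R=\sqrt d$. The usual volume argument places a small ball inside the localization set. A polyhedron with few facets is much larger than its inscribed ball, and the next lemma exploits this.

\begin{lemma}\label{lem:margin}
Let $K_0=\R^d$, $z_i=z_{K_{i-1}}$ and $K_i=K_{i-1}\cap\{x:\ip{g_i}{x-z_i}\le0\}$, where $g_i\neq0$. Let $\delta>0$. If some $\xi$ with $\|\xi\|\le\sqrt d$ satisfies $\ip{g_i}{z_i-\xi}\ge\delta\|g_i\|$ for all $i\le n$, then $n\le3d(1+\log_+(3/\delta))$.
\end{lemma}

Since function values are not available, we choose the output by a certificate \cite{NOR10}.

\begin{lemma}\label{lem:cert}
Suppose that for every $\xi$ with $\|\xi\|\le R$ there is an $i\le n$ with $\ip{\nabla f(x_i)}{x_i-\xi}\le\eps$. Then a convex combination $\bar x$ of the $x_i$, computable from these gradients, satisfies $f(\bar x)-f^*\le\eps$.
\end{lemma}

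Algorithm~\ref{alg:1} queries a point between the incumbent $y$ and the centroid $z$. Either a gradient step decreases $f$ substantially, or the gradient gives a cut through $z$ with a large margin.

\begin{algorithm}[ht]
\caption{Accelerated Gaussian cutting planes ($R=\sqrt d$)}\label{alg:1}
\begin{algorithmic}[1]
\STATE Set $t=4L_1/(d^2\eps)$ and $n=\lfloor3d(1+\log_+(6\kappa_1/d^2))\rfloor+1$
\STATE Let $y$ be the output of $d$ steps of NAG, and let $K=\R^d$
\WHILE{fewer than $n$ cuts have been made}
\STATE Set $z=z_K$, $x=(y+tz)/(1+t)$ and $g=\nabla f(x)$; if $g=0$, return $x$
\IF{$\ip g{x-y}-\|g\|^2/(2L_1)\le-t\eps/2$}
\STATE $y\leftarrow x-g/L_1$
\ELSE
\STATE $K\leftarrow K\cap\{\xi:\ip g{\xi-z}\le0\}$, and record $(x,g)$
\ENDIF
\ENDWHILE
\STATE Return the point $\bar x$ of Lemma~\ref{lem:cert} for the recorded pairs
\end{algorithmic}
\end{algorithm}

\begin{proposition}\label{prop:1}
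Under Assumption~\ref{as:1}, if $\kappa_1\ge d^2$, then Algorithm~\ref{alg:1} finds an $\eps$-accurate point with at most $12d+3d\log(\kappa_1/d^2)$ gradient queries.
\end{proposition}

\subsection{Cuts from Curvature}\label{sec:curv}
Under Assumption~\ref{as:2}, one finite-difference Hessian removes the dependence on $L_1$.

\begin{lemma}\label{lem:precond}
With $d+1$ gradient queries one can find an affine change of variables after which
\begin{equation}\label{eq:normal}
\|x^*\|\le\sqrt d,\qquad \nabla^2f\text{ is $M$-Lipschitz},\qquad\|\nabla^2f(0)\|\le2M\sqrt d,
\end{equation}
where $M=8L_2R^3/d^{3/2}$.
\end{lemma}

An ordinary cut removes a constant fraction of the mass. We will instead remove all but a polynomially small fraction with four queries. The idea is that a short step can fail to decrease $f$ for only two reasons. Either the gradient is small, and then the cut is deep, or the curvature is large, and then two nearby gradients confine the minimizer to a thin wedge.

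We describe one phase, which reduces the error from $2m$ to $2$. For the rest of this section, assume \eqref{eq:normal} with
\begin{equation}\label{eq:phase}
M=d^2/m^{30},\qquad C_0\log(2d)\le m\le d^{1/8},
\end{equation}
where $C_0$ is a large absolute constant. In particular, $m$ and $d$ are large. Set $\tau=m^7/d$ and $\theta=m^{-4}$. For an \emph{anchor} $y$, define
\[
G(w)=\frac{f((1-\tau)y+\tau w)-f(y)}{\tau}.
\]
This function is convex, satisfies $G(w)\le f(w)-f(y)$, and its gradient costs one query. It is almost quadratic, since its Hessian has Lipschitz constant $M\tau^2=m^{-16}$. The first subroutine estimates its value from gradients.

\begin{lemma}[$\mathsf{Test}$]\label{lem:test}
Let $\|y\|,\|w\|\le d$. With $O(\log d)$ queries, including $\nabla G(w)$, one can find either a point $y'\in[y,w]$ with $f(y')\le f(y)-\tau/4$, or a number $A\ge3/8$ with $1.8A\le G(w)+1\le2A$.
\end{lemma}

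The second subroutine, $\mathsf{Step}(w,A,K)$, works as follows. Let $z=z_K$ and $\Sigma=\Sigma_K$, and put
\[
p=w+\theta(z-w),\qquad g=\nabla G(p),\qquad\nu=\sqrt{g^\top\Sigma g},\qquad s=\Sigma g/\nu,
\]
with $s=0$ if $g=0$. Query $\nabla G$ at the four points $p$, $p_1=p-\theta ms$ and $p_\pm=p\pm s/m$. If one of them, say $v$, satisfies $\frac12\ip{\nabla G(w)+\nabla G(v)}{v-w}\le-\theta A/10$, return $v$ as an \emph{improvement}. Otherwise return the \emph{cut}
\[
K'=K\cap\{\xi:\ \ip g{\xi-p}\le-A,\ \ \ip{\nabla G(p_+)}{\xi-p_+}\le0,\ \ \ip{\nabla G(p_-)}{\xi-p_-}\le0\}.
\]

\begin{lemma}[$\mathsf{Step}$]\label{lem:step}
Let $A$ be as in Lemma~\ref{lem:test} and let $\|w-z_K\|\le3m^4$. An improvement $v$ satisfies $G(v)+1\le(1-\theta/25)(G(w)+1)$. A cut retains every $\xi\in K$ with $G(\xi)\le-1$, and it satisfies $\mu(K')\le m^{-1/2}\mu(K)$.
\end{lemma}

\begin{algorithm}[ht]
\caption{One phase with cuts from curvature}\label{alg:2}
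\begin{algorithmic}[1]
\STATE Input: an anchor $y$. Set $K=\R^d$
\STATE Start a \emph{block}: set $K_0=K$ and $w=z_K$ \label{l:block}
\STATE Run $\mathsf{Test}$ at $w$. If it returns $y'$, set $y\leftarrow y'$ and go to line~\ref{l:block} \label{l:test}
\STATE Run $\mathsf{Step}(w,A,K)$. If it returns an improvement $v$, set $w\leftarrow v$ and go to line~\ref{l:test} \label{l:step}
\STATE Set $K\leftarrow K'$. If $\mu(K)<d^{-3d}$, return $y$
\STATE If $\mu(K)<e^{-m^7}\mu(K_0)$, go to line~\ref{l:block}; otherwise go to line~\ref{l:step}
\end{algorithmic}
\end{algorithm}

\begin{proposition}\label{prop:2}
Assume \eqref{eq:normal} and \eqref{eq:phase}. Started from an anchor of norm at most $d$ and error at most $2m$, Algorithm~\ref{alg:2} returns a point of norm at most $d$ and error at most $2$. It uses $O(d\log d/\log m)$ gradient queries.
\end{proposition}

\section{Complexity Analysis}
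We now state the main results. Their proofs are in Appendices~\ref{app:L1}--\ref{app:window}.

\begin{theorem}\label{thm:L1}
Under Assumption~\ref{as:1}, for all $k,d\ge1$ there is a deterministic method that makes at most $k$ gradient queries and returns $x$ with
\[
f(x)-f^*\le C\,\frac{L_1R^2}{k^2}\,e^{-k/(4d)}.
\]
Consequently, $\Nd\le Cd\log(1+\sqrt{\kappa_1}/d)$ whenever $\kappa_1\ge4$.
\end{theorem}

Since $e^{-k/(4d)}=O(\min\{1,\sqrt{d/k},d/k\})$, this implies the rates of \cite{JM23} and of \cite{MP26} for dense Hessians, without Assumption~\ref{as:2}. With that assumption more is true.

\begin{theorem}\label{thm:L2}
Let Assumption~\ref{as:2} hold, with $L_1\le\infty$ arbitrary, and let $\gamma\in(0,1]$.
\begin{enumerate}
\item[(a)] $\Nd\le Cd\log(2+\kappa_2)$.
\item[(b)] If $\kappa_2\le d^{7/2-\gamma}$ and $d^\gamma\ge(C\log(2d))^{30}$, then $\Nd\le Cd/\gamma$.
\item[(c)] There are $c_\gamma,C_\gamma>0$, depending only on $\gamma$, such that for $k\ge C_\gamma d$ a deterministic method with $k$ gradient queries has error at most $C_\gamma L_2R^3k^{-7/2+\gamma}e^{-c_\gamma k/d}$.
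\end{enumerate}
\end{theorem}

Part (a) is essentially the classical cutting-plane bound; parts (b) and (c) are the new content. The next theorem shows that both upper bounds are sharp.

\begin{theorem}\label{thm:lower}
For all $d\ge1$, $\kappa_1\in[4,\infty]$ and $\kappa_2\in(0,\infty]$, we have $\Nr\ge cQ$, with $Q$ as in \eqref{eq:Q}.
\end{theorem}

\begin{corollary}\label{cor}
Let $\kappa_1\ge4$. Without Assumption~\ref{as:2}, both $\Nr$ and $\Nd$ are $\Theta(d\log(1+\sqrt{\kappa_1}/d))$. With it, $cQ\le\Nr\le\Nd\le C_\gamma Q$ whenever $\kappa_2\notin(d^{7/2-\gamma},d^{7/2+\gamma})$.
\end{corollary}
\begin{proof}
The quantity $d\log(1+\sqrt{\kappa_1}/d)$ is of order $\min\{\sqrt{\kappa_1},d\}+d\log_+(\kappa_1/d^2)$. This gives the first claim, and the second when $\kappa_1\le d^2$. Now let $\kappa_1>d^2$. If $\kappa_2\le d^{7/2-\gamma}$, use Theorem~\ref{thm:L2}(b), or part (a) if $d$ is bounded in terms of $\gamma$. If $\kappa_2\ge d^{7/2+\gamma}$, then $\log\kappa_2\le(1+\frac7{2\gamma})\log(\kappa_2/d^{7/2})$, and we take the better of Theorems~\ref{thm:L1} and~\ref{thm:L2}(a).
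\end{proof}

\begin{remark}[Unit constants]
Let $L_1=L_2=R=1$ and $\eps\le1/4$, and fix $\gamma$. The complexity is $\Theta(\eps^{-1/2})$ for $\eps\ge d^{-2}$. It stays at $\Theta(d)$ for $d^{-2}\ge\eps\ge d^{-7/2+\gamma}$, and it is $\Theta(d\log(1/\eps))$ for $\eps\le d^{-7/2-\gamma}$.
\end{remark}

Finally, the dependence on $\gamma$ cannot be removed.

\begin{theorem}\label{thm:window}
There is an absolute constant $\gamma_0>0$ with the following property. If $(\log d)^{-1/2}\le\gamma\le\gamma_0$, $\kappa_1\ge d^3$ and $\kappa_2\ge d^{7/2-\gamma}$, then $\Nd\ge cd\log(1/\gamma)$. This holds even if function values are available.
\end{theorem}

\begin{remark}[The critical window]\label{rem:window}
At $\kappa_1=\kappa_2=d^{7/2}$ we have $Q=d$, and $O(d)$ queries to a second-order oracle suffice \cite{CHJJS22}. Nevertheless, for large $d$ our results give $cd\log\log d\le\Nd\le Cd\log d$. For randomized methods we only know $cd\le\Nr\le Cd\log d$.
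\end{remark}

\section{Conclusions}
We determined the gradient complexity of convex minimization with a Lipschitz gradient for all dimensions and accuracies. With a Lipschitz Hessian, we determined it outside the window $\kappa_2=d^{7/2\pm o(1)}$, and showed that the same formula fails inside the window for deterministic methods. Two questions remain: closing the gap in Remark~\ref{rem:window}, and attaining these rates at the arithmetic cost of a quasi-Newton method.

\begin{thebibliography}{CHJJS22}\small
\bibitem[ASS19]{ASS19} Y. Arjevani, O. Shamir, R. Shiff. Oracle complexity of second-order methods for smooth convex optimization. \emph{Math. Program.}, 2019.
\bibitem[BGP17]{BGP17} G. Braun, C. Guzm\'an, S. Pokutta. Lower bounds on the oracle complexity of nonsmooth convex optimization via information theory. \emph{IEEE Trans. Inf. Theory}, 2017.
\bibitem[BHSW20]{BHSW20} M. Braverman, E. Hazan, M. Simchowitz, B. Woodworth. The gradient complexity of linear regression. \emph{COLT}, 2020.
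\bibitem[BJLLS19]{BJLLS19} S. Bubeck, Q. Jiang, Y. T. Lee, Y. Li, A. Sidford. Complexity of highly parallel non-smooth convex optimization. \emph{NeurIPS}, 2019.
\bibitem[BL76]{BL76} H. Brascamp, E. Lieb. On extensions of the Brunn--Minkowski and Pr\'ekopa--Leindler theorems. \emph{J. Funct. Anal.}, 1976.
\bibitem[BL16]{BL16} S. Bubeck, Y. T. Lee. Black-box optimization with a politician. \emph{ICML}, 2016.
\bibitem[BP90]{BP90} K. Ball, A. Pajor. Convex bodies with few faces. \emph{Proc. AMS}, 1990.
\bibitem[BT09]{BT09} A. Beck, M. Teboulle. A fast iterative shrinkage-thresholding algorithm for linear inverse problems. \emph{SIAM J. Imaging Sci.}, 2009.
\bibitem[CHJJS22]{CHJJS22} Y. Carmon, D. Hausler, A. Jambulapati, Y. Jin, A. Sidford. Optimal and adaptive Monteiro--Svaiter acceleration. \emph{NeurIPS}, 2022.
\bibitem[CLLZ25]{CLLZ25} L. Chen, C. Liu, L. Luo, J. Zhang. Faster Newton methods for convex and nonconvex optimization in gradient complexity. arXiv:2501.17488.
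\bibitem[DN23]{DN23} N. Doikov, Yu. Nesterov. Affine-invariant contracting-point methods for convex optimization. \emph{Math. Program.}, 2023.
\bibitem[GN15]{GN15} C. Guzm\'an, A. Nemirovski. On lower complexity bounds for large-scale smooth convex optimization. \emph{J. Complexity}, 2015.
\bibitem[JM23]{JM23} R. Jiang, A. Mokhtari. Accelerated quasi-Newton proximal extragradient: faster rate for smooth convex optimization. arXiv:2306.02212.
\bibitem[Lev65]{Lev65} A. Levin. On an algorithm for the minimization of convex functions. \emph{Soviet Math. Dokl.}, 1965.
\bibitem[LGD+26]{LGD26} T. Loginov, A. Gasnikov, Y. Dorn, A. Shestakov, N. Tupitsa, O. Osmanov, D. Dvinskikh. The complexity of convex optimization with mismatched geometry. arXiv:2609.32910.
\bibitem[LV07]{LV07} L. Lov\'asz, S. Vempala. The geometry of logconcave functions and sampling algorithms. \emph{Random Struct. Algorithms}, 2007.
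\bibitem[MP26]{MP26} A. Mokhtari, F. Patitucci. Improved gradient complexity for quasi-Newton proximal extragradient methods via certified curvature reuse. arXiv:2610.40608.
\bibitem[Nes83]{Nes83} Yu. Nesterov. A method for solving the convex programming problem with convergence rate $O(1/k^2)$. \emph{Dokl. Akad. Nauk SSSR}, 1983.
\bibitem[NOR10]{NOR10} A. Nemirovski, S. Onn, U. Rothblum. Accuracy certificates for computational problems with convex structure. \emph{Math. Oper. Res.}, 2010.
\bibitem[NY83]{NY83} A. Nemirovski, D. Yudin. \emph{Problem Complexity and Method Efficiency in Optimization}. Wiley, 1983.
\bibitem[\v{S}id67]{Sid67} Z. \v{S}id\'ak. Rectangular confidence regions for the means of multivariate normal distributions. \emph{JASA}, 1967.
\bibitem[ZCLZ26]{ZCLZ26} X. Zhang, L. Chen, C. Liu, J. Zhang. Near-optimal convex optimization with lazy second-order oracles. arXiv:2610.03222.
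\end{thebibliography}

\appendix
\section*{Appendix}

\section{Proof of Theorem~\ref{thm:L1}}\label{app:L1}

\begin{proof}[Proof of Lemma~\ref{lem:margin}]
Let $P=\{x:|\ip{g_i}x|\le3\|g_i\|\text{ for all }i\le n\}$ and $r=\min\{1,\delta/3\}$. Then $\xi+rP\subseteq K_n$, and (F4) gives $\mu(P)\ge0.99^n$. Since $P$ is symmetric and $r\le1$,
\[
\mu(\xi+rP)=e^{-\|\xi\|^2/2}\int_{rP}\cosh\ip\xi x\,d\mu(x)\ge e^{-d/2}\mu(rP)\ge e^{-d/2}r^d\,0.99^n.
\]
By (F1), $\mu(K_n)\le0.64^n$. Taking logarithms and using $\log(0.99/0.64)>1/3$ proves the claim.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:cert}]
By the minimax theorem, there are convex weights $\lambda_i$ with $\sum_i\lambda_i\ip{\nabla f(x_i)}{x_i-\xi}\le\eps$ for all $\|\xi\|\le R$. This condition involves only the observed data. Take $\bar x=\sum_i\lambda_ix_i$ and $\xi=x^*$, and use convexity.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:1}]
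After NAG the error is at most $2L_1/d$. By smoothness and convexity,
\[
f(x-g/L_1)-f(y)\le\ip g{x-y}-\|g\|^2/(2L_1).
\]
Each update of $y$ therefore decreases $f$ by at least $t\eps/2=2L_1/d^2$, so there are at most $d$ updates.

Since $x-y=t(z-x)$, at a cut we have $\ip g{z-x}>\|g\|^2/(2L_1t)-\eps/2$. Suppose that some $\xi$ with $\|\xi\|\le\sqrt d$ has $\ip g{x-\xi}>\eps$ for all recorded pairs. Then at every cut
\[
\ip g{z-\xi}>\frac{\|g\|^2}{2L_1t}+\frac\eps2\ge\|g\|\sqrt{\frac\eps{L_1t}}=\frac{d^2}{2\kappa_1}\|g\|.
\]
By the choice of $n$, this contradicts Lemma~\ref{lem:margin}. Hence Lemma~\ref{lem:cert} applies. The number of queries is at most $2d+n\le12d+3d\log(\kappa_1/d^2)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:L1}]
For $k<12d$, use NAG. For $k\ge12d$, Proposition~\ref{prop:1} gives error $e^4L_1R^2d^{-2}e^{-k/(3d)}$, and $(k/d)^2e^{-k/(12d)}$ is bounded. The bound on $\Nd$ follows from NAG if $\kappa_1\le d^2$, and from Proposition~\ref{prop:1} otherwise.
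\end{proof}

\section{Proof of Theorem~\ref{thm:L2}}\label{app:L2}

\subsection{Proof of Lemma~\ref{lem:precond}}
Let $\lambda=L_2R$. Forward differences at $0$ with step $R/\sqrt d$ estimate $\nabla^2f(0)$ with Frobenius error at most $\lambda/2$. Let $B$ be the Frobenius projection of this estimate onto the symmetric positive semidefinite matrices, which does not increase the error. By Taylor's theorem, $e=\nabla f(0)+Bx^*$ has norm at most $\lambda R$.

Put $P=I+B/\lambda\succeq I$ and $x_1=-(\lambda P)^{-1}\nabla f(0)$. Then $P(x^*-x_1)=x^*+e/\lambda$, so $\|P^{1/2}(x^*-x_1)\|\le2R$ and $\|x_1\|\le3R$. Consequently $\nabla^2f(x_1)\preceq B+\frac72\lambda I\preceq4\lambda P$. The function $u\mapsto f(x_1+2Rd^{-1/2}P^{-1/2}u)$ now satisfies \eqref{eq:normal}.\qed

\subsection{Proof of Lemma~\ref{lem:test}}
By \eqref{eq:normal} and $M\le d^2$, on the ball of radius $d$ we have
\begin{equation}\label{eq:crude}
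\|\nabla^2f\|\le3d^3,\qquad\|\nabla f\|\le6d^4,\qquad f-f^*\le6d^5.
\end{equation}
Let $\varphi(t)=(f(y+t\tau(w-y))-f(y))/\tau$ on $[0,1]$. It is convex, with $\varphi(0)=0$, $\varphi(1)=G(w)$ and $|\varphi'|\le d^6$.

Choose a grid $0=t_0<\dots<t_J=1$ that contains $1/2$. Let its two end cells have length at most $d^{-7}$, and let every other cell have length at most $1/20$ of its distance to $\{0,1\}$. A geometric grid does this with $J=O(\log d)$. Query $\varphi'$ on the grid. For $t\in\{1/2,1\}$, let $U(t)$ be the right Riemann sum of $\varphi'$ over $[0,t]$. Then $\varphi(t)\le U(t)\le\varphi(t)+E$, where
\[
E=\sum_i(t_{i+1}-t_i)(\varphi'(t_{i+1})-\varphi'(t_i))\le\frac1{20}\int_0^1\min\{t,1-t\}\varphi''(t)\,dt+\frac2d\le\frac{\varphi(1)-2\varphi(1/2)+1}{20}.
\]
If $U(t)\le-1/4$ for one of the two values of $t$, return $y'=y+t\tau(w-y)$. Otherwise return $A=(U(1)+1)/2>3/8$. In this case $\varphi(1/2)\ge-1/4-E$, so $20E\le2A+1/2+2E$ and hence $E\le A/5$. The claim follows from $2A-E\le G(w)+1\le2A$.\qed

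\subsection{Proof of Lemma~\ref{lem:step}}
We have $\ip gs=\nu$, and $\|s\|\le1$ by (F3). Each of the four points $v$ is thus within distance $4$ of $w$. The quantity tested by $\mathsf{Step}$ is the trapezoidal estimate of $G(v)-G(w)$, whose error is at most $4^3m^{-16}/12\le\theta A/100$. An improvement therefore decreases $G$ by at least $0.09\,\theta A\ge\theta(G(w)+1)/25$.

If there is no improvement, then
\begin{equation}\label{eq:noimp}
G(v)\ge G(w)-\theta A/8\qquad\text{for }v\in\{p,p_1,p_+,p_-\}.
\end{equation}
When $G(\xi)\le-1$, convexity gives $\ip{\nabla G(v)}{\xi-v}\le-1-G(v)\le-1.8A+\theta A/8\le-A$. So the cut retains $\xi$.

It remains to bound the mass of $K'$. Let $B=A+\ip g{z-p}$, so that the first constraint defining $K'$ reads $\ip g{\xi-z}\le-B$. By convexity,
\[
G(p)-G(w)\le\ip g{p-w}=\tfrac\theta{1-\theta}(B-A).
\]
Together with \eqref{eq:noimp}, this gives $B\ge7A/8$ and $G(p_1)-G(p)\ge-\theta A/8-2\theta B\ge-3\theta B$.

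\medskip\noindent\textbf{Case I:} $B\ge m\nu/6$. If $g=0$, then $K'$ is empty. Otherwise Chebyshev's inequality gives $\mu_K(K')\le36/m^2$.

\medskip\noindent\textbf{Case II:} $B<m\nu/6$. Then $m\nu>1$. Put $q=\nabla^2G(p)s$ and $\lambda=\ip qs$. By Taylor's theorem,
\[
-\tfrac12\theta m\nu\le G(p_1)-G(p)\le-\theta m\nu+\tfrac12(\theta m)^2\lambda+\tfrac16m^{-16}(\theta m)^3.
\]
The last term is at most $\theta m\nu/4$, so $\lambda\ge\nu/(2\theta m)=m^3\nu/2$.

Write $\nabla G(p_\pm)=g\pm q/m+e_\pm$, where $\|e_\pm\|\le m^{-16}$. The other two constraints imply
\[
\pm\tfrac1m\ip q{\xi-p}\le\ip{g+e_\pm}{p-\xi}+\tfrac1m|\ip{g+e_\pm}s|+\lambda/m^2.
\]
By Chebyshev's inequality and (F3), outside a set of $\mu_K$-measure $3/m^2$ we have $|\ip g{\xi-z}|\le m\nu$ and $|\ip{e_\pm}{\xi-z}|\le m^{-15}$. For such $\xi$:
\begin{itemize}
\item $\ip g{p-\xi}\le A-B+m\nu\le2m\nu$;
\item the terms containing $e_\pm$ sum to at most $m^{-16}(3m^4+m+1)\le m\nu$;
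\item $|\ip gs|/m\le m\nu$.
\end{itemize}
Hence every such $\xi\in K'$ lies in the slab $|\ip q{\xi-p}|\le4m^2\nu+\lambda/m\le9\lambda/m$. By Cauchy--Schwarz, $\sqrt{q^\top\Sigma q}\ge\ip qs=\lambda$. Now (F2) gives $\mu_K(K')\le18/m+3/m^2$.

In both cases $\mu_K(K')\le m^{-1/2}$, because $m$ is large.\qed

\subsection{Proof of Proposition~\ref{prop:2}}
\textbf{Step 1: the subroutines apply.} Consider a block with anchor $\|y\|\le d$, and let $z_0=z_{K_0}$. By (F3), $\|z_0\|^2\le6d\log d$, and every centroid $z$ used in the block satisfies $\|z-z_0\|\le\sqrt{2m^7}\le m^4$. An improvement lies within $1/m$ of the segment $[w,z]$. So after $j\le m^5$ improvements we have $\|w-z_0\|\le m^4+j/m\le2m^4$. Thus $\|w-z\|\le3m^4$ and $\|w\|\le d$, and both lemmas apply up to that point.

Initially $G(w)+1\le d^6$ by \eqref{eq:crude}, and $\mathsf{Step}$ is called only if $G(w)+1\ge1.8A>1/2$. By Lemma~\ref{lem:step}, the block therefore has at most $25m^4\log(2d^6)+1<m^5$ improvements. So the lemmas apply throughout the block, and the next anchor again has norm at most $d$.

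\textbf{Step 2: the number of queries.} There are at most $6d\log d/\log m+1$ cuts, each costing four queries. Tests and improvements cost $O(m^5\log d)=O(m^6)$ queries per block. At most $8m/\tau=8d/m^6$ blocks end with a new anchor, and at most $3d\log d/m^7+1$ end in another way. The total is $O(d\log d/\log m)$.

\textbf{Step 3: correctness.} Let $T$ be the ball of radius $d^{-2}$ around $x^*$. By \eqref{eq:crude}, $f\le f^*+1$ on $T$. Since $T$ contains a cube of side $2d^{-5/2}$, we have $\mu(T)\ge d^{-3d}$ for large $d$. Suppose the final anchor has error greater than $2$. Then so do all earlier anchors, and hence $G(\xi)\le f(\xi)-f(y)<-1$ on $T$ in every block. No cut removes a point of $T$, which contradicts $\mu(K)<d^{-3d}$.\qed

\subsection{Completing the Proof}
We first apply Lemma~\ref{lem:precond}.

(a) Make $n\ge d$ cuts as in Lemma~\ref{lem:margin} with $g_i=\nabla f(z_i)$, stopping if a gradient vanishes. By (F1) and (F3), $\|z_i\|\le\sqrt{2n}$, so \eqref{eq:normal} gives $\|g_i\|\le M(3\sqrt d+\|z_i\|)^2\le20Mn$. If the hypothesis of Lemma~\ref{lem:cert} fails for the points $z_i$ and radius $\sqrt d$, then Lemma~\ref{lem:margin} applies with $\delta=\eps/(20Mn)\ge d/(160\kappa_2n)$. It gives $n/d\le3+3\log_+(480\kappa_2n/d)$, which is false for $n=\lceil Cd\log(2+\kappa_2)\rceil$.

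(b) Define
\[
m_0^{30}=d^\gamma/16,\qquad m_{j+1}=m_j^{31/30},\qquad u_j=Mm_j^{30}/d^2.
\]
Then $u_{j+1}=m_ju_j$ and $2u_0=L_2R^3d^{\gamma-7/2}\le\eps$. Let $J\ge0$ be the least index with $m_{J+1}^{30}\ge d^{7/2}$. For $j\le J$ we have $C_0\log(2d)\le m_j\le d^{7/60}$, so $f/u_j$ satisfies \eqref{eq:normal} and \eqref{eq:phase} with $m=m_j$. Moreover, $f(0)-f^*\le2Md^{3/2}\le2u_{J+1}$.

Starting from $0$, run Algorithm~\ref{alg:2} on $f/u_j$ for $j=J,J-1,\dots,0$. Phase $j$ reduces the error from $2u_{j+1}$ to $2u_j$. Since $\log m_j$ grows geometrically in $j$, the total number of queries is $O(d\log d/\log m_0)=O(d/\gamma)$.

(c) Let $k\ge C_\gamma d$. Part (b) with $\gamma/2$, or part (a) if $d$ is bounded in terms of $\gamma$, gives error $L_2R^3d^{-7/2+\gamma/2}$. Part (a) gives error $2L_2R^3e^{-ck/d}$. The smaller of the two is at most their geometric mean with weights $1-\gamma/7$ and $\gamma/7$, and hence at most $2L_2R^3d^{-7/2+\gamma}e^{-c\gamma k/(7d)}$. Half of the exponential factor absorbs $(k/d)^{7/2-\gamma}$.\qed

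\section{Proof of Theorem~\ref{thm:lower}}\label{app:lower}
In the lower bounds we treat the output as one more query. It suffices to give hard instances whose parameters $\kappa_1,\kappa_2$ are at most the prescribed ones. When the instance is random, we may fix the random seed of the method. Note that $\Nr\ge1$, because the functions $\frac12\|x\pm Re_1\|^2$ have no common $\eps$-accurate point when $\eps\le R^2/4$.

\subsection{Quadratic Instances}
\begin{lemma}\label{lem:wishart}
If $n\le d$ and $\kappa_1\ge Cn^2$, then $\Nr+1>cn$, even for quadratic functions.
\end{lemma}
\begin{proof}
We use only $n$ coordinates. For $r\in\{n,n+1\}$, let $X$ be an $r\times(n+1)$ standard Gaussian matrix. Put $W=X^\top X$ and $f(x)=(x,1)^\top W(x,1)$. A query is answered by one product with $W$, and we may assume that the $k\le cn$ vectors being multiplied are orthonormal.

In an orthonormal basis that starts with the first of these vectors, the Bartlett decomposition reads
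\[
W=\begin{pmatrix}\alpha&\sqrt\alpha\,\beta^\top\\ \sqrt\alpha\,\beta&\beta\beta^\top+W'\end{pmatrix}.
\]
Here $\alpha\sim\chi^2_r$, $\beta$ is standard Gaussian, $W'$ is Wishart with $r-1$ degrees of freedom, and the three are independent. The first product reveals $(\alpha,\beta)$, and later products reduce to products with $W'$. By induction, the transcript is a function, the same for both values of $r$, of independent variables $\alpha_j\sim\chi^2_{r-j+1}$ for $j\le k$ and of Gaussian vectors whose law does not depend on $r$.

The symmetrized Kullback--Leibler divergence between $\chi^2_l$ and $\chi^2_{l+1}$ is $\frac12(\psi(\frac{l+1}2)-\psi(\frac l2))=O(1/l)$, where $\psi$ is the digamma function. By Pinsker's inequality, the two transcripts are within total variation distance $0.1$ if $c$ is small.

For $r=n+1$, $\min f$ is the squared distance from the last column of $X$ to the span of the others, so it has law $\chi^2_1$. The output therefore has value at most $0.01$ with probability at most $0.1$. This value is part of the transcript, so for $r=n$ the probability is at most $0.2$.

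For $r=n$, we have $f^*=0$, and $(x^*,1)$ spans the kernel of $X$, which is a uniformly random line. Thus $\|x^*\|^2\le Cn$ and $\|W\|\le Cn$ with probability at least $0.9$. With $\eps=0.01$, the instance is admissible and the method fails with probability at least $0.7$.
\end{proof}

\subsection{Smoothing}
Let $\zeta\in\R^n$ have independent coordinates with density $\pi$ proportional to $(1-t^2)^4$ on $[-1,1]$. For $g:\R^n\to\R$, put $g_\eta(x)=\E g(x+\eta\zeta)$. Product kernels are used in the same way in \cite{LGD26}.

\begin{lemma}\label{lem:smooth}
If $g$ is convex and $\Gamma$-Lipschitz, then $g_\eta$ is convex and $\Gamma$-Lipschitz, $g_\eta\ge g$, $\|D^2g_\eta\|\le C\Gamma/\eta$ and $\|D^3g_\eta\|\le C\Gamma/\eta^2$. The value and gradient of $g_\eta$ at $x$ depend only on the restriction of $g$ to $x+[-\eta,\eta]^n$.
\end{lemma}
\begin{proof}
The inequality $g_\eta\ge g$ is Jensen's, and only the derivative bounds need further proof. Let $a_i=(\pi'/\pi)(\zeta_i)$ and $b_i=(\pi''/\pi)(\zeta_i)$. These variables have mean zero and finite variance. Integration by parts gives, for $j=1,2$,
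\[
D^{j+1}g_\eta(x)[h,\dots,h]=(-\eta)^{-j}\,\E\bigl[\ip{\nabla g(x+\eta\zeta)}h\,Z_j\bigr],
\]
where $Z_1=\sum_ih_ia_i$ and $Z_2=\sum_ih_i^2b_i+2\sum_{i<l}h_ih_la_ia_l$. The summands are uncorrelated, so $\E Z_j^2\le C\|h\|^{2j}$. Cauchy--Schwarz and polarization finish the proof.
\end{proof}

\subsection{Hiding a Point in the Cube}
\begin{lemma}\label{lem:hide}
Let $q=100d$, and let $\vartheta$ be uniform on $\{1/q,2/q,\dots,1\}^d$. Suppose that a query $x$ reveals the pairs $(i,\vartheta_i)$ with $|x_i-\vartheta_i|\ge\|x-\vartheta\|_\infty-1/q$. With probability at least $0.9$, each of the first $k=\lceil d/40\rceil$ queries satisfies $\|x-\vartheta\|_\infty\ge1/100$.
\end{lemma}
\begin{proof}
If $d\le40$, then $k=1$ and the failure probability is at most $(2d+1)/q\le0.03$. Now let $d>40$, so that $k\le d/20$.

We simulate the oracle by \emph{probes} of the form ``is $\vartheta_i=t$?'', skipping those that were already asked and those for coordinates already found. Given $x$, scan the pairs $(i,t)$ in decreasing order of $|x_i-t|$ until a true pair is met. Then also scan the remaining pairs whose distance is within $1/q$ of that pair's distance. This second scan makes at most $4d$ probes, which we call \emph{extra}. After the last query, keep probing until all coordinates are found.

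Call a coordinate \emph{early} if it is found within its first $q/2$ probes. An unfound coordinate is uniform on its unprobed values, independently of the others. So the number of early coordinates is binomial with parameters $d$ and $1/2$, and it is at least $d/4$ except with probability $e^{-d/8}<0.01$.

An extra probe that is among the first $q/2$ probes of its coordinate succeeds with conditional probability at most $2/q$. Extra probes thus find at most $8dk/q\le d/250$ early coordinates in expectation. By Markov's inequality, they find fewer than $d/5$ except with probability $0.02$. The first scans find at most $k\le d/20$ coordinates in total.

Hence, with probability at least $0.97$, some early coordinate $i$ is still unfound after the $k$ queries, and so it has been probed fewer than $q/2$ times. But a query with $\|x-\vartheta\|_\infty<1/100$ would have scanned all pairs $(i,t)$ with $|x_i-t|\ge1/100$, and there are more than $q/2$ of these.
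\end{proof}

\begin{lemma}\label{lem:stages}
For every integer $S\ge1$, if $\min\{\kappa_1/d^2,\kappa_2/d^{7/2}\}\ge C^S$, then $\Nr+1>dS/80$.
\end{lemma}
\begin{proof}
Let $\vartheta^1,\dots,\vartheta^S$ be independent copies of $\vartheta$. Put
\[
\sigma_s=1000^{-s},\qquad a_s=2^{-s},\qquad c_s=\sum_{r\le s}\sigma_r\vartheta^r,\qquad\ell_1=0,\qquad\ell_{s+1}=\ell_s+2a_s\sigma_{s+1}.
\]
Let $g^s(x)=\ell_s+a_s\|x-c_s\|_\infty$ and $g=\max_sg^s$. The instance is $f=g_\eta$ with $\eta=a_S\sigma_S/(400d)$.

For $r>s$ we have $\|c_r-c_s\|_\infty\le2\sigma_{s+1}$ and $2a_s\sigma_{s+1}\le\ell_r-\ell_s\le3a_s\sigma_{s+1}$. It follows that $g(c_S)=\ell_S$, and that
\begin{equation}\label{eq:hide}
g^r(x)\le g^s(x)\qquad\text{if }r>s\text{ and }\|x-c_s\|_\infty\ge8\sigma_{s+1}.
\end{equation}
Say that $x$ is \emph{near} $c_s$ if $\|x-c_s\|_\infty<\sigma_s/100$. A point near $c_s$ is also near $c_{s-1}$ for $s\ge2$.

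We have $f(c_S)\le\ell_S+\eta$ and $f\ge g^S$. So $f$ has a minimizer in $[-1,1]^d$, and every point that is not near $c_S$ has error greater than $\eps=a_S\sigma_S/200$. With $R=\sqrt d$, Lemma~\ref{lem:smooth} gives $\kappa_1\le C^Sd^2$ and $\kappa_2\le C^Sd^{7/2}$.

Let $t_s$ be the index of the first query near $c_s$, and let $t_0=1$ and $c_0=0$. Suppose that $x$ is not near $c_s$. By \eqref{eq:hide}, $g=\max_{r\le s}g^r$ on the cube $x+[-\eta,\eta]^d$. On that cube, $g^s$ depends only on the coordinates $i$ with $|x_i-c_{s,i}|\ge\|x-c_s\|_\infty-2\eta$, and $2\eta\le\sigma_s/q$. So, given $\vartheta^1,\dots,\vartheta^{s-1}$, the answer at $x$ can be computed from the oracle of Lemma~\ref{lem:hide} for $\vartheta^s$ at the point $(x-c_{s-1})/\sigma_s$. In particular, the queries up to and including number $t_{s-1}$ do not depend on $\vartheta^s$.

By Lemma~\ref{lem:hide}, $t_s\ge t_{s-1}+k$ with probability at least $0.9$. By Markov's inequality, with probability at least $0.8$ this holds for at least $S/2$ values of $s$. In that case $t_S>kS/2\ge dS/80$.
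\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Lemma~\ref{lem:wishart} and $\Nr\ge1$ give $\Nr\ge c\min\{\sqrt{\kappa_1},d\}$. If $\min\{\kappa_1/d^2,\kappa_2/d^{7/2}\}\ge C$, then Lemma~\ref{lem:stages} gives the second term of $Q$. Otherwise that term is $O(d)$, and it is nonzero only when the first term equals $d$.
\end{proof}

\section{Proof of Theorem~\ref{thm:window}}\label{app:window}
The instance has $S$ stages, and each costs $\Omega(d)$ queries. Later stages are steeper. They remain smooth enough because they use longer chains, and a wall hides them from earlier queries. Taking $\gamma_0$ small makes $d$ large.

Let $\smax_\eta$ denote the function $(\max)_\eta$ of Lemma~\ref{lem:smooth}. It is convex and nondecreasing, and $\max\le\smax_\eta\le\max+\eta$. Arguments that are more than $2\eta$ below the largest one can be deleted without changing its value or gradient.

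\medskip\noindent\textbf{Step 1: the function.} Let $\beta_1=\lceil d^\gamma\rceil$ and $\beta_{s+1}=\beta_s^{12}$, and let $S$ be the largest index with $\beta_S\le d^{1/200}$. Then $c\log(1/\gamma)\le S\le\log\log d$. Also $\beta_1\ge e^{\sqrt{\log d}}$, which exceeds any fixed power of $\log d$. Put
\[
b_s=\beta_s^{10},\quad n_s=\Bigl\lfloor\frac d{10b_s}\Bigr\rfloor,\quad n=\sum_{s\le S}n_sb_s,\quad\Delta=\frac1{10S},\quad\eta_s=\frac\Delta{40n_s},\quad\rho=d^{-2/5}.
\]
Note that $Sd/20\le n\le Sd/10$. Split $1,\dots,n$ into $S$ consecutive stages, where stage $s$ consists of $n_s$ consecutive blocks of length $b_s$. Let $s(t)$ be the stage of $t$.

We will choose unit vectors $v_t$, orthonormal within each stage, and vectors $p_t$ of norm at most one. Let the columns of $V_{s,j}$ be the vectors $v_t$ in block $j$ of stage $s$. Define
\begin{gather*}
h_s(w)=\Bigl(\eta_s^2+b_s\sum_{l<b_s}(w_l-w_{l+1})^2\Bigr)^{1/2}-w_1,\qquad u_{s,j}(x)=h_s(\beta_sV_{s,j}^\top x)-4j\eta_s,\\
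F_s=\smax_{\eta_s}(u_{s,1},\dots,u_{s,n_s})-s\Delta.
\end{gather*}
The wall $H$ is the smoothing of $\max_t\{\rho\ip{p_t}x-t/(10n)\}$ with radius $1/(30n\rho\sqrt d)$. On the smoothing cube, each affine piece changes by at most $1/(30n)$. The instance is the convex function
\[
f=\smax_{\Delta/10}\bigl(-\tfrac45,\ H-1,\ F_1,\dots,F_S\bigr).
\]
We will use two properties of $h_s$. First, $h_s(w)\ge0$ if $w_{b_s}=0$, by Cauchy--Schwarz. Second, $h_s(w+e)\le h_s(w)+3b_s\|e\|_\infty$.

\medskip\noindent\textbf{Step 2: smoothness.} For $i=1,2,3$, the $i$-th derivative of $u_{s,j}$ is $O(\beta_s^{6i}\eta_s^{1-i})$. The blocks of a stage act on orthogonal subspaces, so the same bounds hold for the vector $(u_{s,j})_j$ in the Euclidean norm. By Lemma~\ref{lem:smooth} and the chain rule, the first three derivatives of $F_s$ are
\[
O(\beta_s^6),\qquad O(Sd\beta_s^2),\qquad O(S^2d^2/\beta_s^2).
\]
Those of $H$ are $O(1)$, $O(Sd^{0.7})$ and $O(S^2d^{1.8})$. One more application of the chain rule gives $\|D^2f\|\le S^Cd^{1.01}\cdot C$ and $\|D^3f\|\le S^Cd^{2-2\gamma}\cdot C$. With $R=\sqrt d$ and $\eps=1/2$, we obtain $\kappa_1\le d^3$ and $\kappa_2\le d^{7/2-\gamma}$.

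\medskip\noindent\textbf{Step 3: the adversary.} Let $x_t$ be the $t$-th query. Let $Y_t$ be the span of the block sums $V_{s,j}\mathbf 1$ over all blocks completed before time $t$. Let $r_t$ be the distance from $x_t$ to $Y_t$. Let $p_t$ be the unit vector along the component of $x_t$ orthogonal to $Y_t$, with $p_t=0$ if $r_t=0$.

Choose $v_t$ uniformly among the unit vectors orthogonal to $Y_t$, to the earlier $v_{t'}$ of the current stage, and to all queries of the current stage, including $x_t$. These form the sphere of a subspace of dimension at least $d/2$. Answer the query using $f$ with the later blocks, later stages and later pieces of the wall deleted, and with the unchosen columns of the current block set to zero.

Given the past, $\ip{v_t}p$ is centered and sub-Gaussian with variance proxy $2/d$ for any $\|p\|\le1$. Let $\Lambda=\log d$. By the Azuma--Hoeffding inequality and a union bound, with positive probability the following hold for all $t$:
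\begin{equation}\label{eq:good}
\max_{t'\ge t}|\ip{v_{t'}}{p_t}|\le\frac\Lambda{\sqrt d},\qquad
\Bigl|\sum_{t'\ge t}\frac{\ip{v_{t'}}{p_t}}{\beta_{s(t')}}\Bigr|\le\Lambda,\qquad
\Bigl|\sum_{t':\,s(t')>s(t)}\frac{\ip{v_{t'}}{v_t}}{\beta_{s(t')}}\Bigr|\le\frac\Lambda{\beta_{s(t)+1}}.
\end{equation}
Indeed, each of these $O(n^2)$ events fails with probability at most $2e^{-\Lambda^2/4}$. Fix an outcome for which \eqref{eq:good} holds.

\medskip\noindent\textbf{Step 4: the answers agree with $f$.} Let $t$ be position $l$ of block $j$ in stage $s$.

The coordinates $l,\dots,b_s$ of $V_{s,j}^\top x_t$ vanish. Hence the value and gradient of $u_{s,j}$ at $x_t$ do not involve later columns, and $u_{s,j}(x_t)\ge-4j\eta_s$. For $j'>j$ we have $u_{s,j'}(x_t)=\eta_s-4j'\eta_s\le u_{s,j}(x_t)-3\eta_s$, so later blocks can be deleted. Moreover,
\begin{equation}\label{eq:high}
f(x_t)\ge F_s(x_t)\ge-(s+0.1)\Delta\ge-0.11.
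\end{equation}

For $t'>t$ we have $p_{t'}\perp Y_t$, so $\ip{p_{t'}}{x_t}\le r_t=\ip{p_t}{x_t}$. Later pieces of the wall therefore lie below piece $t$ on the whole smoothing cube and can be deleted. Also $H(x_t)\ge\rho r_t-0.1$.

For $t'\ge t$ we have $v_{t'}\perp Y_t$, so $|\ip{v_{t'}}{x_t}|\le\Lambda r_t/\sqrt d$ by \eqref{eq:good}. Thus, for $s'>s$,
\[
F_{s'}(x_t)\le-s'\Delta+3\beta_S^{11}\Lambda r_t/\sqrt d\le-(s+1)\Delta+d^{-0.04}\rho r_t.
\]
If $\rho r_t\le2$, this is at least $\Delta/2$ below $F_s(x_t)$. Otherwise it is at least $\Delta/2$ below $H(x_t)-1\ge0.45\rho r_t$. In both cases the later stages can be deleted.

\medskip\noindent\textbf{Step 5: the minimum.} Let $x^*=\sum_tv_t/\beta_{s(t)}$. The block sums are mutually orthogonal, so $\|x^*\|^2=\sum_sn_sb_s/\beta_s^2\le d$.

Earlier stages contribute nothing to $V_{s,j}^\top x^*$. By \eqref{eq:good}, $\beta_sV_{s,j}^\top x^*=\mathbf 1+e$ with $\|e\|_\infty\le\Lambda\beta_s^{-11}$. Hence $F_s(x^*)\le-1+3\Lambda/\beta_s\le-0.9$.

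Blocks completed before time $t$ contribute nothing to $\ip{p_t}{x^*}$. The earlier vectors of the current block contribute at most $\sqrt{b_S}$, and the remaining vectors contribute at most $\Lambda$ by \eqref{eq:good}. Hence $H(x^*)\le\rho(\sqrt{b_S}+\Lambda)\le0.1$.

All nonconstant arguments of the outer $\smax$ are therefore at most $-0.9$ at $x^*$, and so $f(x^*)=-4/5=\min f$. By \eqref{eq:high}, each of the first $n$ queries has error greater than $1/2$. This proves $\Nd\ge n\ge cd\log(1/\gamma)$.\qed

\end{document}
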